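\documentclass[oneside,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\UT}{\mathrm{UT}}
\newcommand{\odd}{\mathrm{odd}}
\newcommand{\ev}{\mathrm{ev}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{addendum}[theorem]{Addendum}

\title[Odd degree Morava $K$-theory of $\UT_3(\F_4)$]{Odd degree Morava $K$-theory of the unitriangular group $\UT_3(\F_4)$}
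\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Morava $K$-theory $K(n)^\ast(BG)$ of the group $G$ of unitriangular $3\times 3$ matrices over $\F_4$ has non-zero classes of odd degree for every $n\geq 2$. This disproves the evenness conjecture of Hopkins, Kuhn and Ravenel at the prime $2$, with a group of the least possible order, $64$. Odd classes also exist for all Heisenberg groups over $\F_4$ and for the simple group $\PSL_3(\F_4)$. At every prime $p$ they exist for $\GL_N(\F_p)$ once $N\geq 14$ and $n\geq 6$.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We will show that the Morava $K$-theory of a finite $2$-group need not be concentrated in even degrees. For a prime $p$ and a height $n\geq 1$, the theory $K(n)$ has coefficient ring $\F_p[v_n^{\pm1}]$, with $v_n$ in degree $-2(p^n-1)$. Its value on the classifying space of a finite group $G$ has finite dimension over the coefficients. Hopkins, Kuhn and Ravenel \cite[Theorem B]{HKR} related it to the commuting $n$-tuples of elements of $p$-power order in $G$:
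\begin{equation}\label{eq:hkr}
\dim K(n)^{\ev}(BG)-\dim K(n)^{\odd}(BG)=|\Hom(\Z_p^n,G)/G|\,.
\end{equation}
The right hand side is the rank of Morava $E$-theory in characteristic zero, and it controls only the difference of the two dimensions. They conjectured that $K(n)^{\odd}(BG)$ always vanishes.

The conjecture holds for many groups, including abelian and symmetric groups \cite{HKR} and general linear groups over finite fields of characteristic different from $p$ \cite{Tanabe}. Kriz \cite{Kriz} found a counterexample for $p=3$. Kriz and Lee \cite{KL} extended it to all odd primes, showing that the unitriangular group $\UT_4(\F_p)$ has odd classes at every height $n\geq 2$. At the prime $2$ the known results are positive. For instance, Schuster and Yagita \cite{SY} proved the conjecture for extraspecial $2$-groups at height two, and Schuster \cite{Schuster} proved it for all groups of order $32$. To our knowledge the case $p=2$ has remained open. In this paper we settle it in the negative.

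Our method has parallels with Gritschacher's computation \cite{Grit} of the equivariant cohomology of the space of commuting pairs in $\GL_n(\C)$. He rules out torsion by comparing a Hochschild-type spectral sequence over the two-torus with an answer known in characteristic zero. He then pulls classes back from an infinite loop space and evaluates them on an abelian group by means of a Hopf ring product. Evenness of Morava $K$-theory is a question of the same kind, with (\ref{eq:hkr}) as the answer in characteristic zero, and some of our ingredients are analogous. The infinite loop space is now an Eilenberg--MacLane space, and the two-torus again gives a spectral sequence which collapses. This time, however, the two sizes disagree.

\subsection{Our main theorem}
For $m\geq 1$ let $G_m$ be the Heisenberg group of triples $(u,v,c)\in \F_4^m\times\F_4^m\times \F_4$ with the product
\[
(u,v,c)(u',v',c')=(u+u',\,v+v',\,c+c'+u\cdot v')\,.
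\]
It has order $4^{2m+1}$, and $G_1=\UT_3(\F_4)$ is a Sylow $2$-subgroup of $\GL_3(\F_4)$.

\begin{theorem}\label{thm:main}
Let $p=2$. For all $m\geq 1$ and $n\geq 2$ we have $K(n)^{\odd}(BG_m)\neq 0$.

Moreover,
\[
\dim K(2)^{\odd}(BG_m)\;\geq\; m\binom{4m}{2m}-\frac{31}{4}\,16^m\,.
\]
\end{theorem}

The lower bound is positive for $m\geq 481$ and grows like a constant multiple of $\sqrt m\,16^m$. We note some consequences of the theorem.
\begin{enumerate}
\item[(1)] The conjecture fails at the prime $2$ for a group of order $64$, and for no smaller group. Indeed, Schuster's theorem and the K\"unneth formula cover all $2$-groups of order at most $32$, and $K(n)^\ast(BG)$ embeds into the Morava $K$-theory of a Sylow subgroup.
\item[(2)] $K(n)^\ast(BG_m)$ is not spanned by transfers of Euler classes of complex representations, since these have even degree. Thus $G_m$ is not good in the sense of \cite{HKR}.
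\item[(3)] The Morava $E$-theory $E_n^\ast(BG_m)$ is not free over $E_n^\ast$ for $n\geq 2$. It is even after inverting $2$ by \cite{HKR}, so freeness would force $K(n)^\ast(BG_m)$ to be even.
\end{enumerate}

The odd classes persist in groups of Lie type in their defining characteristic.

\begin{theorem}\label{thm:main2}
\begin{enumerate}
\item[(a)] Let $p=2$ and let $G$ be $\GL_3(\F_4)$ or $\PSL_3(\F_4)$. Then $K(n)^{\odd}(BG)\neq 0$ for all $n\geq 2$.
\item[(b)] At the prime $p$ we have $K(n)^{\odd}(B\GL_N(\F_p))\neq 0$ if $p=2$, $N\geq 12$ and $n\geq 4$, or if $p$ is odd, $N\geq 14$ and $n\geq 6$.
\end{enumerate}
\end{theorem}

The idea of looking for an odd class in the first cohomology of a group acting on the Morava $K$-theory of another group is due to Kriz \cite{Kriz}. In his work a cyclic quotient acts on the Morava $K$-theory of a normal subgroup. In ours the \emph{dual} of the centre acts on the Morava $K$-theory of the \emph{quotient} by the centre. This action is provided by the chromatic Fourier transform \cite{HL,BCSY}. We do not determine the exact dimension of the odd part.

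\subsection{Outline of the paper}
In Section \ref{sec:ss} we express the Morava $K$-theory of a central extension $C\to G\to V$ as the homotopy orbits, and also the homotopy fixed points, of an action of the dual of $C$ (Proposition \ref{prop:action}).

In Section \ref{sec:action} we compute this action for the groups $G_m$. Up to free summands the resulting module is a sum of syzygies of the trivial module (Proposition \ref{prop:module}).

In Section \ref{sec:count} we pass to the two-torus and compare with the number of commuting pairs. This proves the inequality of Theorem \ref{thm:main}, which already disproves the conjecture.

In Section \ref{sec:smallest} we follow one class through a Tate spectral sequence and obtain an odd class for $G_1$ (Corollary \ref{cor:order64}). This argument is independent of Section \ref{sec:count}.

In Section \ref{sec:linear} we pass to higher heights and finish the proofs of both theorems. Appendix \ref{sec:appendix} contains the facts about the Tate spectral sequence that we need.

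\section{A spectral sequence for central extensions}\label{sec:ss}

\subsection{Preliminaries}
Until Section \ref{sec:linear} the prime is $2$ and $K=K(2)$. We set $v_2=1$, so that $K$-cohomology is graded by $\Z/6$. For a $K$-module spectrum $Y$ we write $\dim Y=\sum_{j=0}^5\dim_{\F_2}\pi_jY$. We put $k=\F_4$ and write $\bar\alpha=\alpha^2$ for $\alpha\in k$.

The formal group law of $K$ agrees with $x+w+x^2w^2$ up to terms of degree at least seven, and its $2$-series is $x^4$. Hence $K^\ast(BC_2)=\F_2[x]/(x^4)$, where $x$ is the Euler class of the non-trivial complex character. The scheme $\Gamma=\Spec k[x]/(x^4)$ is a group under
\[
x\oplus w=x+w+x^2w^2\,.
\]
For $\alpha\in k$ the map $x\mapsto\alpha x$ is an endomorphism of $\Gamma$, and $\alpha x\oplus\beta x=(\alpha+\beta)x$. So $\Gamma$ takes values in $k$-vector spaces.

For an elementary abelian $2$-group $V$ of rank $r$ we put
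\[
M(V)=k\otimes_{\F_2}K^\ast(BV)\cong k[x_1,\dots,x_r]/(x_1^4,\dots,x_r^4)\,.
\]
We grade this ring by $\Z/3$, with $M(V)_d=k\otimes K^{2d}(BV)$, so that each $x_i$ has degree one. There is an isomorphism $\Spec M(V)\cong\Gamma\otimes_{\F_2}V$, natural in $V$.

\subsection{The Fourier transform}
Let $\Sph$ be the $K(2)$-local sphere. We rely on the following theorem.

\begin{theorem}[\cite{HL}, \cite{BCSY}]\label{thm:fourier}
Let $C$ be an elementary abelian $2$-group and let $D=\Hom(C,\F_2)$. In the category of $K(2)$-local spectra the following hold.
\begin{enumerate}
\item[(a)] There is an equivalence of $\mathbb E_\infty$-rings $\Sph[D]\simeq\Sph^{K(C,2)}$, natural in $C$.
\item[(b)] For a fibre sequence $F\to Y\to K(C,2)$ of $\pi$-finite spaces, the natural map $\Sph^Y\otimes_{\Sph^{K(C,2)}}\Sph\to\Sph^F$ is an equivalence.
\end{enumerate}
\end{theorem}

With coefficients in Morava $E$-theory this is due to Hopkins and Lurie \cite[\S5.3, \S5.4]{HL}. The form above is a special case of the work of Barthel, Carmeli, Schlank and Yanovski \cite[Theorems A and B]{BCSY}. For $\Z/p^r$-modules their equivalence (a) is defined over a higher cyclotomic extension of the sphere. That extension is Galois with group $(\Z/p^r)^\times$, so for $p^r=2$ it is the sphere itself.

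Take $C=\F_2$. The generator of $D$ defines a unit $e\in K^0(K(\F_2,2))$, and $1,e$ is a basis of $K^\ast(K(\F_2,2))$. For a space $Y$ and $\sigma\in H^2(Y;\F_2)$ let $e_\sigma\in K^0(Y)$ be the pullback of $e$ along $\sigma$. For general $C$, naturality shows that $t\in D$ corresponds to the pullback of $e$ along $K(t,2)$. Applying this with $C=0$ and $C=\F_2^2$ gives
\begin{equation}\label{eq:additive}
e_0=1\,,\qquad e_{\sigma+\sigma'}=e_\sigma e_{\sigma'}\,.
\end{equation}

\begin{proposition}\label{prop:action}
Let $C\to G\to V$ be a central extension with $C$ and $V$ elementary abelian $2$-groups. Let $\tau\in H^2(V;C)$ be its class and $D=\Hom(C,\F_2)$. There is a spectrum $X_0$ with an action of $D$ such that $X=K\wedge X_0$ has the following properties.
\begin{enumerate}
\item[(i)] $\pi_{-\ast}X=K^\ast(BV)$, and $t\in D$ acts by multiplication by $e_{t_\ast\tau}$.
\item[(ii)] $X_{hD}\simeq X^{hD}\simeq K^{BG}$.
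\end{enumerate}
The construction is natural for automorphisms of the extension.
\end{proposition}

\begin{proof}
Let $X_0=\Sph^{BV}$. The map $\tau\colon BV\to K(C,2)$ makes it a module over $\Sph^{K(C,2)}\simeq\Sph[D]$, that is, a $K(2)$-local spectrum with an action of $D$. Classifying spaces of finite groups are $K(2)$-locally dualisable \cite[\S8]{HS}, so $K\wedge X_0\simeq K^{BV}$. This gives (i).

By naturality, the base point of $K(C,2)$ corresponds to the augmentation of $\Sph[D]$. The fibre of $\tau$ is $BG$. So Theorem \ref{thm:fourier}(b) identifies $\Sph^{BG}$ with the $K(2)$-localisation of $(X_0)_{hD}$. Smashing with $K$ gives $X_{hD}\simeq K^{BG}$. Finally, $X^{tD}$ is a module over $K^{tD}$, which is zero by \cite{GS}. Hence the norm map $X_{hD}\to X^{hD}$ is an equivalence.
\end{proof}

\subsection{The spectral sequence}\label{sec:tate}
We extend scalars to $k$. By Proposition \ref{prop:action} there is a homotopy fixed point spectral sequence
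\[
E_2=H^\ast(D;M(V))\Longrightarrow k\otimes K^\ast(BG)\,.
\]
It maps to the Tate spectral sequence of $X$, which has $\hat E_2=\hat H^\ast(D;M(V))$. We call the group cohomology degree the \emph{filtration}. Since $\pi_\ast X$ is even, $d_r=0$ for even $r$. For odd $r$ the differential $d_r$ is defined on a subquotient of $\hat H^i(D;M(V)_d)$ and takes values in a subquotient of
\begin{equation}\label{eq:degree}
\hat H^{i+r}\big(D;M(V)_{d-(r-1)/2}\big)\,.
\end{equation}

\begin{proposition}\label{prop:ss}
\begin{enumerate}
\item[(a)] The pages $\hat E_r$ with $r\leq 7$ are modules over $H^\ast(D;k)$, and $d_3$ and $d_5$ are linear. For $\ell\in H^1(D;\F_2)$ and $y\in\hat E_7$ we have
\[
d_7(\ell y)=\ell^8y+\ell\, d_7(y)\,.
\]
\item[(b)] Let $\kappa\in H^1(D;M(V)_d)$ be a non-zero class which is hit by a differential in the Tate spectral sequence. Then $\kappa$ detects a non-zero element of $k\otimes K^{2d+1}(BG)$.
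\end{enumerate}
\end{proposition}

The proof is in Appendix \ref{sec:appendix}.

\section{Determination of the action}\label{sec:action}

By (\ref{eq:additive}), the action in Proposition \ref{prop:action} is determined by a single class. Let $\sigma\in H^2(C_2\times C_2;\F_2)$ be the cup product of the generators of the two factors. It is classified by the product $K(\F_2,1)\times K(\F_2,1)\to K(\F_2,2)$ which underlies the Hopf ring of Ravenel and Wilson.

\begin{lemma}\label{lem:weil}
In $K^\ast(BC_2\times BC_2)=\F_2[x,w]/(x^4,w^4)$ the class $e_\sigma$ equals
\[
e(x,w):=1+xw^2+x^2w+x^3w^3\,.
\]
\end{lemma}

\begin{proof}
The class $\sigma$ vanishes on the second factor, so $e_\sigma=1+\alpha x+\beta x^2+\gamma x^3$ with $\alpha,\beta,\gamma\in\F_2[w]/(w^4)$. The cup product is bilinear, so (\ref{eq:additive}) gives
\[
e_\sigma(x\oplus x',w)=e_\sigma(x,w)\,e_\sigma(x',w)\,.
\]
Comparing the coefficients of $x^2x'^2$ and of $x^2x'$ yields $\alpha=\beta^2$ and $\gamma=\alpha\beta$. Since $e_\sigma$ has degree zero, $\beta$ is $0$ or $w$.

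The map $\sigma\colon BC_2\times BC_2\to K(\F_2,2)$ is surjective in $K(2)$-homology by the theorem of Ravenel and Wilson \cite{RW}; see \cite[Appendix]{JW} or \cite[\S2]{HL} for the prime $2$. So it is injective in cohomology, and $e_\sigma\neq 1$. Hence $\beta=w$.
\end{proof}

The function $e(x,w)$ on $\Gamma\times\Gamma$ is multiplicative in each variable and has square $1$. The formula shows that for $\alpha,\beta\in k$
\begin{equation}\label{eq:hermitian}
e(\alpha x,\beta w)=e(\alpha\bar\beta x,w)\,.
\end{equation}

We now consider $G_m$, which is a central extension of $\F_4^{2m}$ by $C=\F_4$. We identify $D$ with $\F_4$ by $t(c)=\Tr(tc)$. Then $t_\ast\tau$ is the class of the cocycle $\Tr(t\,u\cdot v')$. Write $M=M(\F_4^2)$ for the $D$-module belonging to $G_1$. By (\ref{eq:additive}), the module belonging to $G_m$ is $M^{\otimes m}$ with the diagonal action.

The group $T=\F_4^\times\times\F_4^\times$ acts on $G_1$ by
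\[
(\lambda,\mu)\cdot(u,v,c)=(\lambda u,\mu v,\lambda\mu c)\,.
\]
This makes $M$ a module over $D\rtimes T$. We regard $\lambda$ and $\mu$ as characters of $T$, and put $\nu=\lambda\mu$ and $\chi=\lambda\mu^{-1}$.

\begin{lemma}\label{lem:coordinates}
We have $M=k[a,b,a',b']/(a^4,b^4,a'^4,b'^4)$ for elements $a,b,a',b'$ of degree one such that:
\begin{enumerate}
\item[(i)] $T$ acts on $a,b,a',b'$ by $\lambda,\mu^{-1},\lambda^{-1},\mu$, respectively;
\item[(ii)] $t\in D$ acts on $M$ by multiplication by $e(ta,b)\,e(\bar ta',b')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\omega\in\F_4$ be a primitive cube root of unity. Write $u=u_1\omega+u_2\bar\omega$ and $v=v_1\omega+v_2\bar\omega$ with $u_i,v_i\in\F_2$. Then $\Tr(uv)=u_1v_1+u_2v_2$. Let $x_i$ and $w_i$ be the Euler classes of the characters $u_i$ and $v_i$, and put
\[
a=\omega x_1\oplus\bar\omega x_2\,,\quad a'=\bar\omega x_1\oplus\omega x_2\,,\quad b=\bar\omega w_1\oplus\omega w_2\,,\quad b'=\omega w_1\oplus\bar\omega w_2\,.
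\]
This is an invertible change of coordinates, because $\omega^2+\bar\omega^2=1$. As homomorphisms $\Gamma\otimes\F_4^2\to\Gamma$, the functions $a,b,a',b'$ send $\gamma\otimes(u,v)$ to $u\gamma,\bar v\gamma,\bar u\gamma,v\gamma$. Thus, for any $\lambda,\mu\in\F_4$, the endomorphism $(u,v)\mapsto(\lambda u,\mu v)$ multiplies them by $\lambda,\bar\mu,\bar\lambda,\mu$. This proves (i).

By Lemma \ref{lem:weil} and (\ref{eq:additive}), the element $t=1$ acts by $e(x_1,w_1)e(x_2,w_2)$. On the other hand, (\ref{eq:hermitian}) gives
\begin{align*}
e(a,b)&=e(\bar\omega x_1,w_1)\,e(x_1,w_2)\,e(x_2,w_1)\,e(\omega x_2,w_2)\,,\\
e(a',b')&=e(\omega x_1,w_1)\,e(x_1,w_2)\,e(x_2,w_1)\,e(\bar\omega x_2,w_2)\,.
\end{align*}
The product of these is $e(x_1,w_1)e(x_2,w_2)$, since $\omega+\bar\omega=1$. This proves (ii) for $t=1$. The general case follows by pulling back along $(u,v)\mapsto(tu,v)$.
\end{proof}

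Thus $M=P\otimes P'$ as a $D\rtimes T$-module, where $P=k[a,b]/(a^4,b^4)$ with $t$ acting by $e(ta,b)$, and $P'=k[a',b']/(a'^4,b'^4)$ with $t$ acting by $e(\bar ta',b')$. Both factors split into submodules $P_d$ and $P'_d$ according to the degree $d\in\Z/3$.

For $j\in\Z$ let $\Omega^jk$ be the $j$-th syzygy of the trivial $k[D\rtimes T]$-module. We write $N\sim N'$ if two modules are isomorphic up to projective summands. We will use these standard facts (see \cite{Benson}):
\begin{itemize}
\item $\Omega^ik\otimes\Omega^jk\sim\Omega^{i+j}k$, and $\Omega^{-j}k$ is dual to $\Omega^jk$.
\item $\hat H^i(D;\Omega^jk)\cong\hat H^{i-j}(D;k)$, compatibly with $T$ and with cup products.
\item $\Omega^jk$ has dimension $2|j|+1$ and is annihilated by the square of the augmentation ideal of $kD$.
\end{itemize}

\begin{lemma}\label{lem:P}
As $D\rtimes T$-modules,
\[
P_0\cong kD\oplus k\oplus k\,,\qquad P_1\cong\Omega^{-2}k\otimes\chi^{-1}\,,\qquad P_2\cong\Omega^2k\otimes\chi\,.
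\]
The same holds for $P'$ with $\chi$ replaced by $\chi^{-1}$.
\end{lemma}

\begin{proof}
Put $\xi=ab^2$ and $\eta=a^2b$. They have square zero, and $T$ acts on them by $\nu$ and $\nu^{-1}$. The element $t$ acts by $1+t\xi+\bar t\eta+t^3\xi\eta$. The linear terms for $t=1$ and $t=\omega$ are independent. So the action identifies $kD$ with the subalgebra $\Lambda=k[\xi,\eta]/(\xi^2,\eta^2)$ of $P$, compatibly with $T$.

We have $P_0=\Lambda\oplus ka^3\oplus kb^3$. The elements $a^3$ and $b^3$ are fixed by $T$ and annihilated by $\xi$ and $\eta$.

The module $\Omega^2k$ is the kernel of the map $\Lambda\epsilon_1\oplus\Lambda\epsilon_2\to\Lambda$ which sends $\epsilon_1$ to $\xi$ and $\epsilon_2$ to $\eta$. It has the basis
\[
\xi\epsilon_1\,,\quad\eta\epsilon_1+\xi\epsilon_2\,,\quad\eta\epsilon_2\,,\quad\xi\eta\epsilon_1\,,\quad\xi\eta\epsilon_2\,.
\]
Sending these to $b^2,\ ab,\ a^2,\ a^2b^3,\ a^3b^2$ defines an isomorphism of $\Lambda$-modules onto $P_2$. The second basis vector is fixed by $T$, while $T$ acts on $ab$ by $\chi$. The other four characters also differ by $\chi$. Hence $P_2\cong\Omega^2k\otimes\chi$.

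The coefficient of $a^3b^3$ in a product defines a perfect pairing between $P_1$ and $P_2$. It is invariant under $T$, and under $D$ because $e(ta,b)^2=1$. So $P_1$ is dual to $P_2$. The argument for $P'$ is the same, and $T$ acts on $a'b'$ by $\chi^{-1}$.
\end{proof}

Let $T_0\subseteq T$ be the kernel of $\nu$. It has order three and centralises $D$.

\begin{proposition}\label{prop:module}
\begin{enumerate}
\item[(a)] As a $D$-module, $M^{\otimes m}$ is the sum of a free module and of $\binom{4m}{2m+j}$ copies of $\Omega^{2j}k$ for each $j$ with $|j|\leq 2m$.
\item[(b)] As $D\rtimes T$-modules,
\[
(M_0)^{T_0}\sim k^4\,,\qquad (M_1)^{T_0}\sim\Omega^4k\,,\qquad (M_2)^{T_0}\sim\Omega^{-4}k\,.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
As $D$-modules, $P\sim P'\sim\Omega^{-2}k\oplus k^2\oplus\Omega^2k$. So (a) follows from the identity $(q^{-1}+2+q)^{2m}=\sum_j\binom{4m}{2m+j}q^j$.

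The element $(\lambda,\lambda^{-1})\in T_0$ acts on $P_i\otimes P'_j$ by $\lambda^{i-j}$. Hence $M^{T_0}$ is the sum of the modules $P_i\otimes P'_i$, and the $i$-th of these lies in degree $2i$. The characters $\chi^{\pm1}$ of Lemma \ref{lem:P} cancel in these products, which proves (b).
\end{proof}

\section{Comparison with the number of commuting pairs}\label{sec:count}

The spectral sequence of Section \ref{sec:tate} has differentials which are hard to control. Over the two-torus there is no room for them, and what remains still bounds the size of $K^\ast(BG)$ from below.

\begin{lemma}\label{lem:torus}
In the situation of Proposition \ref{prop:action} suppose that $D$ has rank two, and put $N=M(V)$. Then
\[
2\dim K^\ast(BG)\geq\dim_kH_0(D;N)+\dim_kH^0(D;N)\,.
\]
\end{lemma}

\begin{proof}
Let $t_1,t_2$ be a basis of $D$. Let $L_i$ be the complex line on which $t_i$ acts by $-1$ and the other basis element acts trivially. Then $D$ acts freely on the product of unit circles $\mathbb T=S(L_1)\times S(L_2)$. The quotient is a two-torus, whose fundamental group $\Z^2$ maps onto $D$. We compute the dimension of $Y=(X\wedge\mathbb T_+)_{hD}$ in two ways.

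The cells of $\mathbb T/D$ give a spectral sequence
\[
H_\ast(\Z^2;\pi_\ast X)\Longrightarrow\pi_\ast Y\,.
\]
It has three columns, and $d^2=0$ because $\pi_\ast X$ is even. After extension of scalars, the left hand side is the homology of the Koszul complex $N\to N^2\to N$ of $1-t_1$ and $1-t_2$. Its two outer homology groups are $H^0(D;N)$ and $H_0(D;N)$, and its Euler characteristic is zero. Therefore
\[
\dim Y=2\big(\dim_kH_0(D;N)+\dim_kH^0(D;N)\big)\,.
\]

On the other hand, there are cofibre sequences $S(L_i)_+\to S^0\to S^{L_i}$. The Thom class of $L_i$ gives an equivalence $K\wedge S^{L_i}\simeq\Sigma^2K$ of spectra with $D$-action. So for any spectrum $Z$ with $D$-action,
\[
\dim\,(K\wedge Z\wedge S(L_i)_+)_{hD}\leq 2\dim\,(K\wedge Z)_{hD}\,.
\]
Applying this twice gives $\dim Y\leq 4\dim X_{hD}=4\dim K^\ast(BG)$.
\end{proof}

\begin{lemma}\label{lem:pairs}
The number of conjugacy classes of commuting pairs in $G_m$ is $\frac14(256^m+63\cdot16^m)$.
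\end{lemma}

\begin{proof}
By Burnside's lemma it is the number of commuting triples divided by $|G_m|$. Put $V=\F_4^{2m}$, and let $B\colon V\times V\to\F_4$ be the commutator form, which is symplectic over $\F_4$. A triple in $V$ has $4^3$ lifts to $G_m$, and these commute if and only if the triple is isotropic. By orthogonality of characters, the number of commuting triples is
\[
\sum_{t_1,t_2,t_3\in\F_4}\ \sum_{z_1,z_2,z_3\in V}(-1)^{\Tr(t_1B(z_2,z_3)+t_2B(z_3,z_1)+t_3B(z_1,z_2))}\,.
\]
The inner sum is $|V|^3$ if all $t_i$ vanish. In each of the other $63$ cases, a substitution from $\GL_3(\F_4)$ turns the exponent into $\Tr B(z_1,z_2)$, so the inner sum is $|V|^2$. Now divide $|V|^3+63|V|^2$ by $4|V|$.
\end{proof}

\begin{proposition}\label{prop:bound}
For every $m\geq1$ we have $\dim K^{\odd}(BG_m)\geq m\binom{4m}{2m}-\frac{31}{4}16^m$.
\end{proposition}

\begin{proof}
For a $kD$-module $N$ put $h(N)=\dim H_0(D;N)+\dim H^0(D;N)$. If $N$ is free, then $h(N)=\frac12\dim N$. If $N=\Omega^jk$, then the radical of $N$ lies in its socle, so $h(N)\geq\dim N$.

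The module $M^{\otimes m}$ has dimension $256^m$. By Proposition \ref{prop:module}(a), its non-free part has dimension
\[
\sum_j\binom{4m}{2m+j}(4|j|+1)=16^m+8m\binom{4m}{2m}\,.
\]
Here we used $\sum_j|j|\binom{2l}{l+j}=l\binom{2l}{l}$. Lemma \ref{lem:torus} now gives
\[
\dim K^\ast(BG_m)\geq\tfrac12h(M^{\otimes m})\geq\frac14\Big(256^m+16^m+8m\binom{4m}{2m}\Big)\,.
\]
By (\ref{eq:hkr}), subtracting the number in Lemma \ref{lem:pairs} from the left hand side leaves twice the dimension of the odd part.
\end{proof}

Since $\binom{2l}{l}\geq4^l/(2\sqrt l)$, the bound is at least $16^m(\sqrt{m/8}-31/4)$. This is positive for $m\geq481$.

\section{The smallest counterexample}\label{sec:smallest}

We now take $m=1$ and use the Tate spectral sequence. Its differentials commute with $T$. As $T$ has odd order, the $T_0$-invariants form a spectral sequence of their own, and we work in it throughout this section.

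We first describe $\hat H=\hat H^\ast(D;k)$. Its non-negative part is the polynomial ring $H=k[s_+,s_-]$, where $s_+,s_-\in H^1(D;k)=\Hom(\F_4,k)$ are given by $s_+(t)=t$ and $s_-(t)=\bar t$. By Tate duality the negative part has a basis $[i,j]$ for $i,j\geq0$, dual to the monomials $s_+^is_-^j$. The class $[i,j]$ has degree $-1-i-j$, and
\[
s_+[i,j]=[i-1,j]\,,\qquad s_-[i,j]=[i,j-1]\,.
\]
A symbol with a negative entry is read as zero. In particular, every negative class is annihilated by a power of $s_+$.

The group $T/T_0$ of order three acts on $s_+$ and $s_-$ by mutually inverse non-trivial characters. We record its action as a \emph{weight} in $\Z/3$. Thus $s_\pm$ has weight $\pm1$ and $[i,j]$ has weight $j-i$. Differentials preserve weights.

There is a basis $\ell_1,\ell_2$ of $H^1(D;\F_2)$ with $s_+=\omega\ell_1+\bar\omega\ell_2$ and $s_-=\bar\omega\ell_1+\omega\ell_2$. Since $\omega^8=\bar\omega$, we have $s_+^8=\bar\omega\ell_1^8+\omega\ell_2^8$. So Proposition \ref{prop:ss}(a) gives
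\begin{equation}\label{eq:leibniz}
d_7(s_-y)=s_+^8y+s_-d_7(y)\qquad\text{for }y\in\hat E_7\,.
\end{equation}

Put $R_d^i=\hat H^i(D;(M_d)^{T_0})$. By Proposition \ref{prop:module}(b) there are isomorphisms of $H$-modules, preserving weights,
\[
R_0\cong\hat H^{\oplus4}\,,\qquad R_1\cong\hat H\rho_1\,,\qquad R_2\cong\hat H\rho_2\,,
\]
where $\rho_1\in R_1^4$ and $\rho_2\in R_2^{-4}$ have weight zero. By (\ref{eq:degree}), the differentials run as follows:
\[
d_3\colon R_1\to R_0\to R_2\to R_1\,,\qquad d_5\colon R_1\to R_2\to R_0\to R_1\,,\qquad d_7\colon R_d\to R_d\,.
\]
The weight zero part of $R_1^1$ is spanned by $\kappa=[1,1]\rho_1$.

\begin{proposition}\label{prop:kappa}
The class $\kappa$ is hit by a differential in the Tate spectral sequence.
\end{proposition}

\begin{proof}
\emph{Step 1: the differential on $\rho_2$.} The class $d_3\rho_2$ lies in $R_1^{-1}=\hat H^{-5}\rho_1$ and has weight zero. Hence $d_3\rho_2=c\,[2,2]\rho_1$ for some $c\in k$, and
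\[
d_3(s_+s_-\rho_2)=c\,\kappa\,.
\]
If $c\neq0$ we are done, so we assume that $c=0$. Then $d_3$ vanishes on $H\rho_2$, which is all of $R_2$ in filtrations $\geq-4$. Therefore no non-zero element of $R_1^i$ with $i\geq-1$ is a $d_3$-boundary.

\emph{Step 2: the class $y=[9,0]\rho_1\in R_1^{-6}$ is a cycle for $d_3$ and $d_5$.} This class has weight zero and satisfies $s_-y=0$. The class $d_3y\in R_0^{-3}$ has weight zero, so each of its four components is a multiple of $[1,1]$. It is annihilated by $s_-$, whereas $s_-[1,1]\neq0$. Hence $d_3y=0$.

The elements of $R_0^{-4}$ and $R_0^{-3}$ are annihilated by a power of $s_+$, while $s_+$ acts injectively on $H\rho_2$. So they are $d_3$-cycles. Together with Step 1, this shows that $R_2^{-1}=H^3\rho_2$ and $R_2^0=H^4\rho_2$ pass unchanged to $\hat E_5$. Now $d_5y\in R_2^{-1}$ is annihilated by $s_-$, and $s_-\colon H^3\to H^4$ is injective. Hence $d_5y=0$.

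\emph{Step 3: the class $s_+^8y=[1,0]\rho_1\in R_1^2$ is non-zero in $\hat E_7$.} It is not a $d_3$-boundary, by Step 1. Suppose that it equals $d_5z$ for a $d_3$-cycle $z\in R_0^{-3}$. We may take $z$ to have the same weight as $[1,0]$, namely $-1$. The classes $[2,0]$, $[1,1]$, $[0,2]$ have weights $1$, $0$, $-1$. So each component of $z$ is a multiple of $[0,2]$, and $s_+z=0$. It follows that
\[
[0,0]\rho_1=s_+\,d_5z=d_5(s_+z)=0\quad\text{in }\hat E_5\,.
\]
Then $[0,0]\rho_1\in R_1^3$ is a $d_3$-boundary, which contradicts Step 1.

\emph{Step 4: conclusion.} Since $s_-y=0$, the formula (\ref{eq:leibniz}) gives $s_-d_7(y)=s_+^8y$ in $\hat E_7$. This is non-zero by Step 3, so $d_7y\neq0$. The class $d_7y$ has weight zero and lies in a subquotient of $R_1^1$. It is therefore represented by a non-zero multiple of $\kappa$.
\end{proof}

\begin{corollary}\label{cor:order64}
The group $K(2)^3(B\UT_3(\F_4))$ contains a non-zero $T$-invariant element.
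\end{corollary}

\begin{proof}
By Propositions \ref{prop:kappa} and \ref{prop:ss}(b), the $T$-invariant class $\kappa\in H^1(D;M_1)$ detects a non-zero element of $k\otimes K^3(BG_1)$. Taking $T$-invariants is exact and commutes with extension of scalars.
\end{proof}

\begin{addendum}\label{add:allm}
For $m\geq2$ there is a degree preserving injection $K^\ast(BG_{m-1})\to K^\ast(BG_m)$. Hence $K^{\odd}(BG_m)\neq0$ for all $m\geq1$.
\end{addendum}

\begin{proof}
Let $J$ and $J'$ be the subgroups of $G_m$ on which the last coordinate of $v$, respectively of $u$, vanishes. Each is a direct product $G_{m-1}\times\F_4$, and we have $JJ'=G_m$ and $J\cap J'=G_{m-1}$. Let $\pi\colon J\to G_{m-1}$ be the projection. For $z\in K^\ast(BG_{m-1})$ the double coset formula gives
\[
\res^{G_m}_{J'}\tr_J^{G_m}(\pi^\ast z)=\tr_{G_{m-1}}^{J'}(z)=z\times\tr_1^{\F_4}(1)\,.
\]
For a group of order two the transfer of $1$ is $[2](x)/x=x^3$. So $\tr_1^{\F_4}(1)=x_1^3x_2^3\neq0$, and $\tr_J^{G_m}\circ\pi^\ast$ is injective by the K\"unneth formula.
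\end{proof}

\section{Higher heights and general linear groups}\label{sec:linear}

In this section $p$ is any prime. We use the following theorem of Barthel and Stapleton.

\begin{theorem}[\cite{BS}]\label{thm:BS}
Let $G$ be a finite group such that $K(n)^\ast(BG)$ is even. Let $g_1,\dots,g_h\in G$ be commuting elements of $p$-power order, where $h<n$, and let $Z$ be their centraliser. Then $K(n-h)^\ast(BZ)$ is even.
\end{theorem}

They phrase both conditions as saying that Morava $E$-theory is free and even, which is equivalent by \cite[\S8]{HS}. Taking all $g_i$ trivial, we see that a group with odd classes at height two has odd classes at every height $n\geq2$. With Addendum \ref{add:allm} and Proposition \ref{prop:bound}, this completes the proof of Theorem \ref{thm:main}.

\begin{proof}[Proof of Theorem \ref{thm:main2}(a)]
It suffices to treat $n=2$. In both groups $U=\UT_3(\F_4)$ is a Sylow $2$-subgroup. Its normaliser $B$ is generated by $U$ and the diagonal matrices, which act on $U$ through $T$. If $g\notin B$, then the Bruhat decomposition shows that $U\cap gUg^{-1}$ is conjugate to a product of at most two commuting root subgroups. So this intersection is abelian and has no odd classes.

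Let $z\in K(2)^3(BU)$ be the class of Corollary \ref{cor:order64}. The double coset formula gives
\[
\res^G_U\tr_U^G(z)=[B:U]\,z=z\,.
\]
Hence $\tr_U^G(z)\neq0$.
\end{proof}

For part (b) we realise the groups we need inside centralisers of commuting matrices.

\begin{lemma}\label{lem:centraliser}
Let $W$ be a finite-dimensional $\F_p$-vector space with endomorphisms $\alpha_1,\dots,\alpha_h$, and let $Z\subseteq\GL(W)$ be their centraliser. If $N\geq2\dim W$, then $Z$ is a retract of the centraliser of $h+1$ commuting elements of order dividing $p$ in $\GL_N(\F_p)$.
\end{lemma}

\begin{proof}
Put $\alpha_0=\mathrm{id}_W$ and write $\F_p^N=W\oplus W\oplus W'$. Define operators $x_0,\dots,x_h$ by $x_i(w_1,w_2,w')=(0,\alpha_iw_1,0)$. All products $x_ix_j$ vanish, so the elements $1+x_i$ commute and have order dividing $p$.

An automorphism commuting with $x_0$ induces the same automorphism $\phi$ of $W$ on $\F_p^N/\ker x_0$ and on the image of $x_0$. If it also commutes with $x_1,\dots,x_h$, then $\phi\in Z$. This defines a homomorphism from the centraliser to $Z$, and $\phi\mapsto\phi\oplus\phi\oplus\mathrm{id}$ is a section.
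\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main2}(b)]
For $p=2$ take $W=\F_4^3$, which has dimension $6$ over $\F_2$, and let $\alpha_1$ be multiplication by $\omega$. Then $h=1$ and $Z=\GL_3(\F_4)$, which has odd classes at all heights $\geq2$ by part (a).

For odd $p$ let $W$ be the algebra of upper triangular $4\times4$ matrices over $\F_p$ with constant diagonal. It has dimension $7$ and is generated by three elementary matrices. Let $\alpha_1,\alpha_2,\alpha_3$ be the right multiplications by these. Then $h=3$ and $Z\cong W^\times=\F_p^\times\times\UT_4(\F_p)$, which has odd classes at all heights $\geq2$ by Kriz and Lee \cite{KL}.

In both cases the centraliser in Lemma \ref{lem:centraliser} has odd classes at all heights $\geq2$, because it retracts onto $Z$. By Theorem \ref{thm:BS}, the group $\GL_N(\F_p)$ has odd classes at all heights $n\geq h+3$.
\end{proof}

\appendix

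\section{The Tate spectral sequence}\label{sec:appendix}

We prove Proposition \ref{prop:ss}. The material is standard. The construction of the Tate spectral sequence and of its pairings can be found in \cite[\S10]{GM} and \cite{HR}.

\begin{proof}[Proof of Proposition \ref{prop:ss}(a)]
Give $K$ the trivial action of $D$. Since $X=K\wedge X_0$, the multiplication of $K$ defines an equivariant map $K\wedge X\to X$. It induces a pairing of the Tate spectral sequences of $K$ and of $X$ into that of $X$. This pairing is the cup product on the second page and satisfies the Leibniz rule.

The Tate spectral sequence of $K$ receives a map from the Atiyah--Hirzebruch spectral sequence for $K^\ast(BD)$. There $d_r=0$ for $r<7$, because the coefficients lie in degrees divisible by six. For $D=C_2$ the Euler class $x$ is detected by $\ell^2$. Its relation $x^4=0$ forces $\ell^8$ to be a boundary, and the only possible source is $\ell$. So $d_7\ell=\ell^8$, and by naturality this holds for every $\ell\in H^1(D;\F_2)$.
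\end{proof}

\begin{lemma}\label{lem:comparison}
For every $r\geq2$ the map $E_r^i\to\hat E_r^i$ in filtration $i$ is surjective if $i\geq0$ and bijective if $i\geq r-1$.
\end{lemma}

\begin{proof}
For $r=2$ this is the definition of Tate cohomology. Assume the claim for $r$. If $i\geq0$, then the map is injective on $E_r^{i+r}$. So the $d_r$-cycles in $E_r^i$ are exactly the preimage of the $d_r$-cycles in $\hat E_r^i$. This gives surjectivity on the next page.

If $i\geq r$, then the map is bijective on $E_r^i$ and surjective on $E_r^{i-r}$. So the $d_r$-boundaries in filtration $i$ correspond as well. This gives bijectivity on the next page.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ss}(b)]
Since $\kappa$ is a boundary in the Tate spectral sequence, it is a cycle for all differentials there. Suppose that it survives to $E_r$. Then $d_r\kappa\in E_r^{r+1}$ maps to zero in $\hat E_r^{r+1}$, so it vanishes by Lemma \ref{lem:comparison}. Thus $\kappa$ is a cycle for all differentials in the homotopy fixed point spectral sequence.

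It is not a boundary there, because it has filtration one and that spectral sequence vanishes in negative filtrations. The spectral sequence converges conditionally, and its $E_2$-page is finite in each bidegree. Hence it converges strongly \cite[Theorem 7.1]{Boardman}, and $\kappa$ detects a non-zero element of total degree $2d+1$.
\end{proof}

\end{document}
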